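\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,dsfont,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\1}{\mathds 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\pp}{\mathfrak p}
\newcommand{\sfa}{\mathsf a}
\newcommand{\sfd}{\mathsf d}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\uH}{u_{\rm H}}

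\begin{document}

\title{The Mott threshold for bosons in a lattice of wells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the many-body Schr\"odinger operator for bosons in a three-dimensional periodic array of wells, with $n$ particles per well and a repulsive interaction of strength $1/n$. We make no tight-binding approximation, and all estimates are uniform in the number of wells. We prove that the ground state passes from a Bose-Einstein condensate to a Mott insulator when the tunneling parameter crosses $n^{-2}$, up to logarithmic factors. Above this threshold almost all particles occupy one orbital. Below it, at integer filling, there is a charge gap and no condensate. For large $n$ this determines the critical distance between the wells with an error that tends to zero.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Our subject is the ground state of $N$ repulsive bosons in a lattice of potential wells, with Hamiltonian
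\begin{equation}\label{eq:H}
H_N=\sum_{i=1}^N\big(-\Delta_i+V(x_i)\big)+\frac{\lambda}{n}\sum_{i<j}w(x_i-x_j).
\end{equation}
Here $\lambda>0$ is fixed, $w\ge0$ is a pair potential and, for some $s\ge2$,
\begin{equation}
V(x)=\min_{z\in L\Z^3}|x-z|^s .
\end{equation}
The particles live on the torus $\Lambda=\R^3/ML\Z^3$, which contains $M^3$ wells, and $n=N/M^3$ is the filling. We look for statements that are uniform in $M$, and thus hold in the thermodynamic limit.

With two wells instead of a lattice, this is the model of \cite{RouSpe,OlgRou,OlgRouSpe}. Olgiati and Rougerie \cite{OlgRou} proved that the two lowest levels of the Hartree mean-field operator are split by $T^{1+o(1)}$ as $L\to\infty$, where
\begin{equation}\label{eq:T}
\boxed{T:=e^{-2A(L/2)},\qquad A(r):=\frac{r^{1+s/2}}{1+s/2}.}
\end{equation}
This was used in \cite{OlgRouSpe} to show that the number of particles in each well is squeezed. The motivation behind these works is the transition from a condensate to a Mott insulator, predicted in \cite{Fisher} and observed in \cite{Greiner}. As pointed out in \cite{RouSpe}, two wells only produce a crossover. The two-mode heuristics nevertheless suggest where the transition should occur in a lattice. Tunneling lowers the energy by about $nT$ per barrier if neighboring wells have the same phase. This makes their particle numbers fluctuate, and a fluctuation by one unit costs about $1/n$. The two effects balance when $T\sim n^{-2}$.

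We confirm this prediction for \eqref{eq:H}. For every $\lambda>0$ we obtain
\begin{itemize}
\item almost complete Bose-Einstein condensation when
\begin{equation}\label{eq:above}
n^2T\ge L^{\kappa};
\end{equation}
\item a charge gap of order $1/n$ and absence of condensation, at large integer filling and at unit filling, when
\begin{equation}\label{eq:below}
n^2T\le L^{-\kappa}.
\end{equation}
\end{itemize}
The exponent $\kappa$ is a constant, and $L$ is a power of $\log(1/T)$. So the two regimes are separated by logarithmic factors only.

The rigorous results on the Mott transition that we know of concern lattice models. Aizenman, Lieb, Seiringer, Solovej and Yngvason \cite{ALSSY} exhibited both phases for a half-filled hard-core gas in a staggered potential, using reflection positivity. Insulating phases of Bose-Hubbard models are constructed in \cite{FFU}, and \cite{Yarotsky} is a general stability theorem for gapped lattice systems. In the continuum, condensation in the thermodynamic limit was recently proved by OpenAI for dilute translation-invariant gases \cite{OAI1,OAI2,OAI3}. There, trajectories are modified during a short imaginary time along a random route of cells. The routes have few self-encounters, as in \cite{BPP,HagMos,AMMSS,GarSpe}, and are deformed around defective cells. A related reassignment of points appears in \cite{PerSly}. Section~\ref{sec:transport} and Appendix~\ref{app:routes} follow this scheme, and joint bounds on defective cells also play a central role in \cite{OAI1,OAI2,OAI3}.

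Reaching the threshold raises two new problems.
\begin{itemize}
\item The interaction is as large as the gap between bands, so there is no reduction to one orbital per well. Yet the insulating phase is decided by energies of order $1/n$ per well, far below the Bogoliubov correction.
\item Short times carry no information on coherence. Near the threshold, a given barrier is crossed about once in a time $n$. During that time each particle accumulates an interaction of order $n$.
\end{itemize}
For the first problem we prove strict convexity of the one-well energy, and then run a Peierls argument in space-time. For the second we show that the large interaction factors cancel between neighboring wells. Each barrier is then crossed by many particles whose crossing times are essentially undetermined.

\section{Main results}

We assume that $w$ is continuous, not identically zero, supported in a ball $B(0,r_0)$, and that
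\begin{equation}
w\ge0,\qquad\widehat w\ge0 .
\end{equation}
In particular $w$ is even and $w\le w(0)$. Set $g=\lambda/n$ and $h=-\Delta+V$. Let $\LL\subset\Lambda$ be the set of wells, $Q_z=z+[-L/2,L/2]^3$ the cell of $z\in\LL$, and $N_z$ the number of particles in $Q_z$.

We write $H_k$ for the $k$-particle Hamiltonian with the same coupling $g$, and $E(k)$ for its ground state energy. By the Perron-Frobenius theorem, $E(k)$ is the same with or without Bose symmetry. The ground state $\Psi>0$ of $H_N$ is unique. Its one-body density matrix $\gamma$ has kernel $N\int\Psi(x,Y)\Psi(y,Y)\,dY$ and trace $N$.

Finally, let $\uH>0$ be the normalized minimizer of the one-well Hartree functional
\[
\int_{\R^3}\Big(|\nabla u|^2+|x|^s|u|^2+\frac\lambda2|u|^2\,w*|u|^2\Big),
\]
and let $u_z$ be the restriction of $\uH(\cdot-z)$ to $Q_z$, normalized in $L^2$.

\begin{theorem}[\textbf{Location of the Mott transition}]\label{thm:main}\mbox{}\\
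Fix $s\ge2$, $\lambda>0$, $w$ and $\eps>0$. There are constants $\kappa,L_0,n_0,c,C>0$ such that the following holds for all $L\ge L_0$ and $M\ge10$.
\begin{itemize}
\item[$(i)$] \textbf{Condensate.} Assume \eqref{eq:above}; the filling need not be an integer. Then
\begin{equation}\label{eq:LRO}
\langle u_z,\gamma u_{z'}\rangle\ge(1-\eps)\,n\qquad\text{for all }z,z'\in\LL .
\end{equation}
Hence the orbital $M^{-3/2}\sum_zu_z$ contains at least $(1-\eps)N$ particles.
\item[$(ii)$] \textbf{Mott insulator.} Assume \eqref{eq:below}, and let $n$ be an integer with $n\ge n_0$ or $n=1$. Then there is $\mu\ge0$ such that
\begin{align}
E(N+j)-E(N)&\ge\mu j+\frac cn|j|\qquad\text{for all }j\ge-N,\label{eq:gap}\\
\langle\Psi,|N_z-n|\,\Psi\rangle&\le\eps\qquad\text{for all }z\in\LL,\label{eq:frozen}\\
\|\gamma\|&\le Cn .\label{eq:noBEC}
\end{align}
\end{itemize}
\end{theorem}

Since $\frac{d}{dL}\log(1/T)=(L/2)^{s/2}$ grows faster than $\log L$, the threshold is sharp in terms of the distance between the wells.

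\begin{corollary}[\textbf{Critical distance}]\mbox{}\\
Let
\[
L_c(n):=2\Big(\big(1+\tfrac s2\big)\log n\Big)^{2/(s+2)}
\]
be the solution of $n^2T=1$. For all $\eps,\delta>0$ and all large enough integers $n$, the conclusion of $(i)$ holds for $L_0\le L\le L_c(n)-\delta$, and those of $(ii)$ hold for $L\ge L_c(n)+\delta$.
\end{corollary}

Some remarks are in order.
\begin{enumerate}
\item Let $M\to\infty$ at fixed large $n$. The condensate fraction $\|\gamma\|/N$ stays above $1-\eps$ on one side of $L_c(n)$, and is $O(M^{-3})$ on the other side.
\item There is no smallness condition on $\lambda$, in contrast with \cite{OlgRouSpe}. The restriction on $n$ in $(ii)$ comes only from the one-well inequality \eqref{eq:onewell} below.
\item Inequality \eqref{eq:gap} says that the grand-canonical ground state has exactly $n$ particles per well for an interval of chemical potentials of length $2c/n$. We make no claim on excitations at fixed $N$.
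\item The theorem says nothing in the window $L^{-\kappa}<n^2T<L^\kappa$. In particular we do not prove that there is a single critical point.
\end{enumerate}

The proof is arranged as follows:
\begin{itemize}
\item Section~\ref{sec:prelim}: decay estimates for the many-body problem and for its trajectories.
\item Section~\ref{sec:gap}: the charge gap, and Item $(ii)$.
\item Section~\ref{sec:LRO}: long-range order, and Item $(i)$.
\item Appendices~\ref{app:links} and~\ref{app:routes}: the weight of one tunneling event, and the construction of random routes.
\end{itemize}

\section{Preliminary estimates}\label{sec:prelim}

From now on $L$ is large and $n\ge1$. Constants $c,C>0$ do not depend on $L,n,M$. Unless stated otherwise, $o(1)$ refers to $L\to\infty$, uniformly in $n$ and $M$. We put $W_i=g\sum_{j\ne i}w(x_i-x_j)$. We tile each cell by \emph{small cubes}, with sides bounded below, such that $w(x-y)\ge w(0)/2$ when $x,y$ lie in the same cube. A set of wells, or of \emph{bonds} between nearest-neighbor wells, is \emph{separated} if its members are at least $4L$ apart in the sup norm.

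\subsection{Uniformity results}

Let $h^Q$ be the Neumann realization of $h$ on $Q=Q_0$. Let $e(m)$ be the ground state energy of $m$ particles in $Q$, with Neumann conditions and coupling $g$. Let $e_0$ be the lowest eigenvalue of $-\Delta+|x|^s$ on $\R^3$.

\begin{lemma}[\textbf{One particle in a cell}]\label{lem:onebody}\mbox{}\\
For every $C_0$ there is $\delta_0>0$ such that $h^Q+\varphi$ has a gap at least $\delta_0$ above its ground state, for all large $L$ and all $0\le\varphi\le C_0$. If $\varphi$ is a fixed function on $\R^3$, the lowest eigenvalue and eigenfunction converge to those of $-\Delta+|x|^s+\varphi$.
\end{lemma}

\begin{proof}
Take $L_j\to\infty$ and $\varphi_j\to\varphi$ weakly-$*$ in $L^\infty$. The first two eigenfunctions have bounded kinetic and potential energies. Along a subsequence they converge in $L^2(\R^3)$ to orthonormal eigenfunctions of $-\Delta+|x|^s+\varphi$. The first limit is non-negative, so it is the ground state, which is simple. The two limiting eigenvalues are therefore distinct.
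\end{proof}

\begin{lemma}[\textbf{Cost of one particle}]\label{lem:cost}\mbox{}\\
The function $E$ is non-decreasing. There is a constant $\bar\mu$ such that $E(k+1)-E(k)\le\bar\mu$ for $k\le N$, and $e(n+1)-e(n)\le\bar\mu$ for integer $n$. There is $c_1>0$ such that, for large $n$,
\begin{equation}\label{eq:costlow}
E(k+1)-E(k)\ge e_0+c_1\qquad\text{for all }k\ge N .
\end{equation}
\end{lemma}

\begin{proof}
For the upper bounds, add a particle in a fixed bump function centered at a well $z$, and average over $z$. The added interaction is at most $\lambda w(0)$.

In the ground state of $H_{k+1}$ we have $E(k+1)-E(k)\ge\langle h_1+W_1\rangle\ge0$. Neumann bracketing and Lemma~\ref{lem:onebody} give $\langle h_1\rangle\ge e_0-o(1)$. We may assume $\langle h_1\rangle\le e_0+1$. Then on average half of the particles are within a fixed distance of $\LL$, hence in a set of $CM^3$ small cubes. By Cauchy-Schwarz, $\langle W_1\rangle\ge cg(k/CM^3-1)$, which is bounded below if $k\ge N$ and $n$ is large.
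\end{proof}

\subsection{Decay estimates}

For $0\le r\le L/2$ let $\cO_z^r=\{x\in Q_z:|x-z|\ge r\}$, and let $N_z^r$ be the number of particles in this set. Define
\[
\sfa(r):=\int_0^r\sqrt{(\rho^s-\bar\mu)_+}\,d\rho\ge A(r)-C\log(2+r),\qquad b_L:=L^{-s/2}\log L .
\]
Then
\begin{equation}\label{eq:sfa}
e^{-2\sfa(L/2-b_L)}\le L^CT,\qquad e^{-2\sfa(L/2-r_0-1)}\le T^{3/4}.
\end{equation}

We shall sometimes insert walls. For $S_0\subset\LL$, let $H_k^{S_0}$ have Neumann conditions on both sides of $\partial Q_z$ for $z\in S_0$, and no interaction between particles separated by these walls. Let $E^{S_0}(k)$ be its ground state energy. We call $k$ \emph{stable} if
\[
E^{S_0}(k-j)\ge E^{S_0}(k)-\bar\mu j\qquad\text{for }0\le j\le k .
\]
Without walls, $k=N$ is stable by Lemma~\ref{lem:cost}. With or without walls, a minimizer of $E^{S_0}(k)-\mu'k$ is stable if $\mu'\le\bar\mu$.

\begin{proposition}[\textbf{Many-body Agmon estimate}]\label{pro:agmon}\mbox{}\\
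If $k$ is stable, then for every $S\subset\LL$ and $0\le r\le L/2$,
\begin{equation}\label{eq:agmon}
\frac{1+r^s}2\sum_{z\in S}N_z^r\le H_k^{S_0}-E^{S_0}(k)+Cn|S|\,e^{-2\sfa(r)} .
\end{equation}
\end{proposition}

\begin{proof}
We use localization in Fock space \cite{Lewin}. For a Lipschitz function $\vartheta:\Lambda\to[0,\pi/2]$ and a set $I$ of labels, put $\chi_I=\prod_{i\in I}\sin\vartheta(x_i)\prod_{i\notin I}\cos\vartheta(x_i)$. The IMS formula reads
\begin{equation}\label{eq:IMS}
H_k^{S_0}=\sum_I\chi_IH_k^{S_0}\chi_I-\sum_i|\nabla\vartheta(x_i)|^2 .
\end{equation}
By stability and $w\ge0$, we have $H_k^{S_0}-E^{S_0}(k)\ge\sum_{i\in I}(V(x_i)-\bar\mu+\frac12W_i)$ for every $I$. Hence
\[
H_k^{S_0}-E^{S_0}(k)\ge\sum_i\Big[\big(V-\bar\mu+\tfrac12W_i\big)\sin^2\vartheta-|\nabla\vartheta|^2\Big](x_i).
\]
Let $\sfd$ be the distance for the metric $(V-\bar\mu)_+dx^2$, and let $\cO=\bigcup_{z\in S}\cO_z^r$. Choose $\tan(\vartheta/2)=e^{-\sfd(x,\cO)}$. Then $\vartheta=\pi/2$ on $\cO$, and $|\nabla\vartheta|^2\le(V-\bar\mu)_+\sin^2\vartheta$ elsewhere. The right side above is therefore at least
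\[
\frac12\sum_{x_i\in\cO}\big(1+V(x_i)\big)+\sum_i\sin^2\vartheta(x_i)\Big(\tfrac12W_i-C\1_{V(x_i)\le C}\Big).
\]
The set $\{V\le C\}$ is covered by a bounded number of small cubes per well. In a cube with $m$ particles, $W_i\ge gw(0)(m-1)/2$, so the last bracket is non-negative unless $m\le Cn$. The second sum is thus at least $-Cn\sum_{z'\in\LL}e^{-2\sfd(z',\cO)}$.

Finally, $\sfd(z,\cO_z^r)\ge\sfa(r)$. For $z'\ne z$ we have $\sfd(z',Q_z)\ge\sfa(L/2)+|z-z'|_\infty/L-2$, because a curve must leave $B(z',L/2)$ and then cross the intermediate planes of faces. Summing over $z'$ and $z\in S$ concludes the proof.
\end{proof}

\subsection{Estimates on trajectories}

Let $k$ be stable, with no walls, and let $\Psi_k$ be the ground state of $H_k$. Let $\omega=(\omega_1,\dots,\omega_k)$ be the stationary reversible diffusion with generator $\Delta+2\nabla\log\Psi_k\cdot\nabla$. On a time interval $[t_1,t_2]$ its law $\PP$ is given by the Feynman-Kac formula
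\begin{equation}\label{eq:FK}
\Psi_k(\omega(t_1))\Psi_k(\omega(t_2))\exp\Big(\int_{t_1}^{t_2}\Big[E(k)-\sum_i\big(V(\omega_i)+\tfrac12W_i\big)\Big]dt\Big)\,d\mathbb W .
\end{equation}
Here $\mathbb W$ is the Wiener measure for $\Delta$, with Lebesgue measure on the starting point. The law $\PP$ is invariant under permutations of the labels. If $F_t$ is bounded and piecewise constant in $t$, bounding each semigroup by its norm gives
\begin{equation}\label{eq:FKbound}
\EE\exp\int F_t(\omega(t))\,dt\le\exp\int\sup\operatorname{spec}\big(F_t-H_k+E(k)\big)\,dt .
\end{equation}

Let $\cV_z^r(I)$ be the number of particles that visit $\cO_z^r$ during the time interval $I$.

\begin{proposition}[\textbf{Number of visits}]\label{pro:visits}\mbox{}\\
Consider finitely many pairs $(z,I)$ with $|I|\ge1$, such that pairs with overlapping intervals have separated wells. Let $0<b\le1$ and $r'=(r-b)_+$. If $\alpha>0$ satisfies $\alpha+\alpha^2\le cb^2(1+r'^s)$, then
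\begin{equation}\label{eq:visits}
\EE\exp\Big(\alpha\sum_{(z,I)}\cV_z^r(I)\Big)\le\exp\Big(Cn\,e^{-2\sfa(r')}\sum_{(z,I)}|I|\Big).
\end{equation}
\end{proposition}

\begin{proof}
Let $\cO_z'$ be the $b$-neighborhood of $\cO_z^r$. It is covered by $27$ sets $\cO_{z'}^{r'}$. Put $Y=\sum_{(z,I)}\int_I\#\{i:\omega_i(t)\in\cO_z'\}\,dt$. By \eqref{eq:agmon} and \eqref{eq:FKbound}, $\EE\,e^{(1+r'^s)Y/2}$ is bounded by the right side of \eqref{eq:visits}.

Choose a smooth $f_z$ equal to $1$ on $\cO_z^r$ and to $0$ outside $\cO_z'$, with $|\nabla f_z|\le C/b$. The visitors that stay in $\cO_z'$ during all of $I$ number at most $Y$ in total. For any other visitor, $f_z(\omega_i)$ oscillates by at least $1$ on $I$.

Apply It\^o's formula to the process and to its time reversal. The drift terms cancel, so the increments of $f_z(\omega_i)$ are the average of those of a forward and a backward martingale \cite{LyoZhe}. Hence one of the two, started at its end of $I$, reaches absolute value $1/2$. Stop it there. Let $X$ be the sum, over $i$ and $(z,I)$, of the squares of the stopped forward martingales, and define $\widehat X$ likewise. Then
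\[
\sum\cV_z^r(I)\le Y+4X+4\widehat X .
\]
The forward martingales are mutually orthogonal, and their brackets add up to at most $Cb^{-2}Y$. So $X$ is at most $Cb^{-2}Y$ plus a martingale with bracket at most $Cb^{-2}Y$. Cauchy-Schwarz and the exponential martingale give $\EE\,e^{12\alpha X}\le\EE\,e^{C(\alpha+\alpha^2)b^{-2}Y}$. The same holds for $\widehat X$, and H\"older's inequality concludes.
\end{proof}

A family of events $(\mathcal A_a)$, indexed by wells, bonds or space-time blocks, is called \emph{rare} if
\[
\PP\Big(\bigcap_{a\in S}\mathcal A_a\Big)\le p^{|S|}\quad\text{for all finite }S,\qquad p=o(1).
\]
Every $S$ contains a separated subset of size $c|S|$, so it suffices to check this on separated sets. (For blocks, separation is only required at equal times.) A union of boundedly many rare families is rare. So is the family obtained by replacing each event by the union of those with nearby indices.

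\section{Estimates on the charge gap}\label{sec:gap}

In this section the assumptions of Theorem~\ref{thm:main}$(ii)$ are in force. In particular $n\le T^{-1/2}$.

\subsection{The gap in a single well}

\begin{proposition}[\textbf{Strict convexity of the one-well energy}]\label{pro:onewell}\mbox{}\\
There are $c_2>0$ and $\mu\ge0$, with $c_2$ independent of $n$ and $L$, such that
\begin{equation}\label{eq:onewell}
e(m)-\mu m\ge e(n)-\mu n+2c_2g|m-n|\qquad\text{for all }m\ge0 .
\end{equation}
\end{proposition}

For a fixed trap, expansions of $e(m+1)-e(m)$ are given in \cite{BLMP}. We need a second difference, uniformly in the trap and the coupling, so we give a direct proof.

\begin{proof}
Let first $n\ge n_0$. In this proof $o(1)$ refers to $n\to\infty$, uniformly in $L$.

\smallskip
\noindent\textbf{Step 1. The excitation Hamiltonian.} Fix an integer $m_0\in[n/2,2n]$ and put $\lambda'=gm_0$. Let $u>0$ be the normalized Hartree minimizer on $Q$ at coupling $\lambda'$. Define
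\[
\varphi=w*u^2,\qquad w_0=\langle u,\varphi u\rangle,\qquad f=(\varphi-w_0)u,\qquad D=h^Q+\lambda'\varphi-\mu_{\rm H},
\]
where $\mu_{\rm H}$ is such that $Du=0$. By Lemma~\ref{lem:onebody}, $D\ge\delta_0$ on $u^\perp$. Also $w_0\ge c$, because a fixed fraction of the mass of $u$ lies in some small cube.

The kernel $\widetilde w(x,y)=w(x-y)-\varphi(x)-\varphi(y)+w_0$ is bounded and positive semi-definite, and $\int\widetilde w(x,y)u(y)^2dy=0$. Let $K\ge0$ be the operator on $u^\perp$ with kernel $u(x)\widetilde w(x,y)u(y)$. For $m=m_0+j$ with $|j|\le1$, the $m$-particle Hamiltonian on $Q$ equals
\begin{equation}\label{eq:cell}
\mathcal C_m+\sum_iD_i+g(j-1)\sum_i\big(\varphi(x_i)-w_0\big)+g\sum_{i<i'}\widetilde w(x_i,x_{i'}),
\end{equation}
where $\mathcal C_m=m\mu_{\rm H}+gw_0m(m-1-m_0)-gw_0\binom m2$ has second difference $gw_0$.

The excitation map of \cite{LNSS} identifies the $m$-particle space with the subspace $\cN\le m$ of the Fock space over $u^\perp$. It turns \eqref{eq:cell} into $\mathcal C_m+\HH_j$, where
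\begin{align*}
\HH_j={}&\dG(D)+g(j-1)\dG(\varphi-w_0)+g(m-\cN)\dG(K)+\frac g2\iint\widetilde w\,a_x^*a_y^*a_xa_y\\
&+g\Big[\Big((j-1)a^*(f)+\iint\widetilde w(x,y)u(x)a_x^*a_y^*a_y\Big)\sqrt{m-\cN}\\
&\qquad\quad+\frac12\iint K(x,y)a_x^*a_y^*\sqrt{(m-\cN)(m-\cN-1)}+\text{h.c.}\Big].
\end{align*}
Expanding the square roots, we get on $\cN\le m$
\begin{equation}\label{eq:expand}
\HH_j=\HH+\sqrt g\,(\mathbb A+j\phi)+g(\mathbb B+j\mathbb B')+O\big(g^{3/2}(\cN+1)^3\big),
\end{equation}
with
\[
\HH=\dG(D+\lambda'K)+\frac{\lambda'}2\iint K(a_x^*a_y^*+a_xa_y),\qquad\phi=\sqrt{\lambda'}\big(a^*(f)+a(f)\big).
\]
The symmetric operators $\mathbb A,\mathbb B,\mathbb B'$ do not depend on $j$, are $O((\cN+1)^2)$, and change $\cN$ by at most two.

\smallskip
\noindent\textbf{Step 2. Convergence of ground states.} The Bogoliubov Hamiltonian $\HH$ has a unique ground state $\Omega$. Its gap is the bottom of the spectrum of $(D^{1/2}(D+2\lambda'K)D^{1/2})^{1/2}$, hence at least $\delta_0$ \cite{GreSei,LNSS}. Let $\chi_j$ be the ground state of $\HH_j$. Its energy $\eps_j$ is non-positive, as we see by testing with the vacuum.

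Positivity of $\widetilde w$ in \eqref{eq:cell} gives $\HH_j\ge\delta_0\cN-C$. The terms of $\HH_j$ that change $\cN$ are form-bounded by $C(\cN+1)$. As in \cite{NamRad}, the IMS formula for $F=e^{\alpha\cN}$ then yields
\[
\langle F\chi_j,(\delta_0\cN-C)F\chi_j\rangle\le C\alpha^2\langle F\chi_j,(\cN+1)F\chi_j\rangle .
\]
So $\|e^{\alpha\cN}\chi_j\|\le C$ for a small fixed $\alpha$. The same argument, with $F$ truncated, applies to $\Omega$.

Now test $\HH_j$ with $\1_{\cN\le m}\Omega$ and use \eqref{eq:expand} twice. This gives $\langle\chi_j,\HH\chi_j\rangle\le\inf\operatorname{spec}\HH+C\sqrt g$. By the gap and interpolation, $\|(\cN+1)^k(\chi_j-\Omega)\|=o(1)$ for each fixed $k$, with a suitable choice of phase.

\smallskip
\noindent\textbf{Step 3. The second difference.} For $j\in\{-1,0\}$ write $\Delta_j=\eps_{j+1}-\eps_j$ and $\langle X\rangle=\langle\chi_{j+1},X\chi_j\rangle$. The two eigenvalue equations and \eqref{eq:expand} give
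\begin{equation}\label{eq:Delta}
\Delta_j\langle1\rangle=\sqrt g\,\langle\phi\rangle+g\langle\Omega,\mathbb B'\Omega\rangle+o(g).
\end{equation}
In particular $\Delta_j=O(\sqrt g)$. To evaluate $\langle\phi\rangle$, put $v=\sqrt{\lambda'}(D+2\lambda'K)^{-1}f$ and $\pi=a^*(v)-a(v)$. Then
\[
[\HH,\pi]=\phi,\qquad[\phi,\pi]=\sigma:=2\lambda'\langle f,(D+2\lambda'K)^{-1}f\rangle .
\]
The eigenvalue equations also give
\[
\Delta_j\langle\pi\rangle=\langle\phi\rangle+\sqrt g\,\big\langle[\mathbb A,\pi]+\phi\pi+j\sigma\big\rangle+O(g).
\]
The left side is $o(\sqrt g)$, since $\langle\Omega,\pi\Omega\rangle=0$ by parity. Hence $\langle\phi\rangle=-\sqrt g\,(\sigma'+j\sigma)+o(\sqrt g)$, where $\sigma'$ is bounded and independent of $j$. Inserting this in \eqref{eq:Delta} we find $\Delta_0-\Delta_{-1}=-g\sigma+o(g)$, that is,
\[
e(m_0+1)+e(m_0-1)-2e(m_0)=g(w_0-\sigma)+o(g).
\]
Let $\mathcal K$ be the operator with kernel $u(x)w(x-y)u(y)$, so that $0\le\mathcal K\le w(0)$. Completing a square,
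\[
w_0-\sigma=\min_{v'\perp u}\Big\{\langle u+v',\mathcal K(u+v')\rangle+\frac1{2\lambda'}\langle v',Dv'\rangle\Big\}.
\]
If $\|v'\|^2\le w_0/4w(0)$, the first term is at least $w_0/4$. Otherwise the second is at least $c$. So the second difference of $e$ is at least $cg$ on $[n/2,2n]$.

\smallskip
\noindent\textbf{Step 4. Other particle numbers.} Put $\mu=\frac12(e(n+1)-e(n-1))$ and $F(m)=e(m)-\mu m$. By Step 3, $F(m)-F(n)\ge cg(m-n)^2$ on $[n/2,2n]$. At the two ends of this interval the lower bound is of order $n$.

Let $e^{\rm H}(m)$ be the minimal Hartree energy on $Q$ at mass $m$ and coupling $g$. It is convex in $m$, since the functional is convex in $|u|^2$. A product trial state, $\widehat w\ge0$ and the Hoffmann-Ostenhof inequality give $0\le e^{\rm H}(m)-e(m)\le gw(0)m/2$. Convexity of $e^{\rm H}$ then yields $F(m)-F(n)\ge c|m-n|$ outside $[n/2,2n]$. This proves \eqref{eq:onewell}.

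\smallskip
\noindent\textbf{Step 5. Unit filling.} Let $n=1$, and let $\Pi$ project on the two-particle ground state without interaction. We have $w\ge\frac12\Pi w\Pi-w(0)\Pi^\perp$. With Lemma~\ref{lem:onebody}, this gives $U:=e(2)-2e(1)\ge c$. Writing the Hamiltonian as a sum over pairs, $e(m)\ge me(1)+mU/2$ for $m\ge2$. So \eqref{eq:onewell} holds with $\mu=e(1)+U/4$.
\end{proof}

\subsection{A local energy inequality}

Fix $\mu'$ with $|\mu'-\mu|\le c_2g$. By \eqref{eq:onewell} and Lemma~\ref{lem:cost}, $\mu'\le\bar\mu$. Let $\mathcal E=\min_k(E(k)-\mu'k)$. The minimum exists because $E(k)$ grows quadratically in $k$.

\begin{proposition}[\textbf{Energy of wrong occupations}]\label{pro:local}\mbox{}\\
If $\kappa$ is large enough, then for every separated $S\subset\LL$ and every $k$,
\begin{equation}\label{eq:local}
H_k-\mu'k-\mathcal E\ge c_2g\sum_{z\in S}\big(|N_z-n|-o(1)\big).
\end{equation}
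\end{proposition}

\begin{proof}
Insert walls around the cells of $S$, and let $\mathcal E^S=\min_k(E^S(k)-\mu'k)$. By \eqref{eq:onewell},
\[
H_k-\mu'k\ge H_k^S-\mu'k\ge\mathcal E^S+c_2g\sum_{z\in S}|N_z-n| .
\]
It remains to show that $\mathcal E\le\mathcal E^S+o(g)|S|$.

Let $\Psi'$ be a state achieving $\mathcal E^S$, chosen as a product over the regions separated by the walls. Apply \eqref{eq:IMS} with $\vartheta=\pi/2$ on the walls, $\vartheta=0$ at distance more than $b_L$ from them, and $|\nabla\vartheta|\le C/b_L$. In the term indexed by $I$, the particles of $I$ lie where $V\ge\mu'$, so their contribution can be dropped. The function $\chi_I\Psi'$ vanishes when another particle is on a wall, so it is admissible for the Hamiltonian without walls in the remaining variables. Therefore
\[
\mathcal E^S\ge\mathcal E-\langle W^\times\rangle_{\Psi'}-\Big\langle\sum_i|\nabla\vartheta(x_i)|^2\Big\rangle_{\Psi'},
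\]
where $W^\times$ is the interaction across the walls.

By \eqref{eq:agmon} and \eqref{eq:sfa}, the last term is at most $nTL^C|S|$. This is $o(g)|S|$ by \eqref{eq:below}. Next, $W^\times$ is at most $gw(0)\sum N_z^{L/2-r_0}N_{z'}^{L/2-r_0}$, summed over $z\in S$ and the $26$ neighbors $z'$ of $z$. The two factors are independent in $\Psi'$, and each has expectation at most $CnT^{3/4}\le CT^{1/4}$. So $\langle W^\times\rangle_{\Psi'}=o(g)|S|$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}$(ii)$}

Let $k$ be any minimizer of $E(k)-\mu'k$. It is stable, and we consider its ground state process. We claim that $k=N$.

Put $\tau=n\log L$ and $I_j=[j\tau,(j+1)\tau]$ for $j\ge0$. Call the block $(z,j)$ \emph{good} if, during $I_j$, no particle touches $\partial Q_z$ and $N_z=n$. Call it \emph{bad} otherwise. In a bad block, either some particle touches $\partial Q_z$, or $N_z\ne n$ throughout $I_j$.

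The first kind of event is rare. Indeed, apply Proposition~\ref{pro:visits} with $r=L/2$, $b=b_L$ and $\alpha=c\log L$. It gives $p\le\exp(-c\log L+n^2TL^C)=o(1)$. The second kind is also rare: \eqref{eq:FKbound} and \eqref{eq:local} give $p\le\exp(-c_2g\tau(1-o(1)))\le L^{-c}$.

Say that two blocks are adjacent if their wells are equal or neighbors in the sup norm, and their times differ by at most one step. Let $\mathcal U$ be the set of bad blocks joined to the layer $j=0$ by a chain of adjacent bad blocks. Counting self-avoiding chains, the probability that $\mathcal U$ reaches the layer $j$ is at most $M^3(81p)^j$. So $\mathcal U$ is almost surely finite.

Let $\mathcal U_j=\{z:(z,j)\in\mathcal U\}$. During $I_j$ no particle touches the boundary of $\bigcup_{z\in\mathcal U_j}Q_z$, since this would create another bad block adjacent to $\mathcal U$. Hence
\[
\nu_j:=\sum_{z\in\mathcal U_j}(N_z-n)
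\]
has the same value at both ends of $I_j$. If $N_z\ne n$ at time $(j+1)\tau$, then $(z,j)$ and $(z,j+1)$ are both bad, so $z$ belongs to both or neither of $\mathcal U_j$ and $\mathcal U_{j+1}$. Thus $\nu_j=\nu_{j+1}$. Since $\nu_0=k-N$ and $\nu_j=0$ for large $j$, the claim follows.

Taking $\mu'=\mu\pm c_2g$ gives \eqref{eq:gap}. Taking the expectation of \eqref{eq:local} in $\Psi$, with $S=\{z\}$, gives \eqref{eq:frozen}.

To prove \eqref{eq:noBEC}, let $f\ge0$ be a normalized eigenfunction for the top eigenvalue $\|\gamma\|$. Put $\Psi_f=\int f(x)\Psi(x,\cdot)\,dx$. Test the equation for $\Psi$ against $f\otimes\Psi_f$, and drop the non-negative term containing $W_1$. This gives $\langle f,hf\rangle\le E(N)-E(N-1)\le\bar\mu$.

Let $H$ be the Hamiltonian on Fock space and $\rho$ the density of $\Psi$. By periodicity, $w*\rho\le w(0)n$. Therefore
\[
\big\langle\Psi,[a(f),[H,a^*(f)]]\Psi\big\rangle\le\langle f,hf\rangle+2g\|w*\rho\|_\infty\le C .
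\]
The left side is the sum of the expectations of $H-E(N)$ in $a^*(f)\Psi$ and in $a(f)\Psi$. By \eqref{eq:gap} it is at least
\[
(\mu+c_2g)(\|\gamma\|+1)+(c_2g-\mu)\|\gamma\|\ge2c_2g\|\gamma\| .
\]
Hence $\|\gamma\|\le Cn$. \qed

\section{Long-range order}\label{sec:LRO}

We now assume \eqref{eq:above}, so that $n\ge T^{-1/2}$, and we work with the process of $\Psi$. We show that the configuration left after removing a particle from a well hardly depends on the well.

The parameters are chosen in the following order. First $\delta=c_1/(32\lambda w(0))$, with $c_1$ from \eqref{eq:costlow}. Then comes a large radius $R$, then $\kappa$, and finally $L_0$. New constants may depend on $R$. Define
\[
\ell=2\log L,\qquad q=L^{\kappa/20},\qquad J=\Big\lceil\frac{q^8}{nT}\Big\rceil,\qquad\tau=(J+3)\ell,\qquad\cW=[-\tau-\ell,\tau+\ell].
\]
The interaction of two trajectories during the window $\cW$ is at most $\theta:=gw(0)|\cW|$. Since $n^2T\ge q^{20}$,
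\begin{equation}\label{eq:params}
nTJ\ge q^8,\qquad\theta\le C\ell q^{-12},\qquad|\cW|\,T^{3/4}=o(1).
\end{equation}

\subsection{Adding and removing trajectories}

Let $B_z=B(z,R)$ and $D_z=B(z,L/2-r_0)$ be open balls. Given $\omega$, put $W_t(x)=g\sum_iw(x-\omega_i(t))$. The \emph{weight} of a set of one-particle paths $\zeta$ is the integral of $\exp(-\int(V+W_t)(\zeta(t))\,dt)$ over this set, with respect to $\mathbb W$. If some positions are prescribed, the weight means the corresponding density.

We call the well $z$ \emph{regular} if:
\begin{itemize}
\item[(R1)] during each interval $[j,j+1]$, $j\in\Z$, that meets $\cW$, at most $C_1n$ particles visit $Q_z$ and at most $\delta n$ visit $Q_z\setminus B_z$;
\item[(R2)] at most $\delta n$ particles visit $Q_z\setminus D_z$ during $\cW$;
\item[(R3)] $N_z\ge7\delta n$ at time $0$.
\end{itemize}
Here $C_1$ is a large constant, independent of $R$.

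A \emph{piece} is a pair $\pp=(z,[t_1,t_2])$ with $t_1<t_2$ in $\ell\Z\cap[-\tau,\tau]$. Let $Z_\pp$ be the weight of the paths on $[t_1,t_2]$ that stay in $D_z$ and have both ends in $B_z$. Let $\cS_\pp$ be the set of particles that stay in $D_z$ during $\cW$ and lie in $B_z$ at the times $t_1-\ell,t_1,t_2,t_2+\ell$. If $z$ is regular, then
\begin{equation}\label{eq:stayers}
|\cS_\pp|\ge2\delta n .
\end{equation}
We abbreviate $Z_z$ and $\cS_z$ when $\pp=(z,[-\tau,\tau])$.

The next lemma is a version of Widom's insertion formula \cite{Widom}. It is the source of the cancellation between wells.

\begin{lemma}[\textbf{Ratios of weights}]\label{lem:widom}\mbox{}\\
Let $\cP$ and $\cM$ be families of pieces, with at most three pieces per well in total. Let $\nu(t)$ be the number of pieces of $\cP$ with $t\in[t_1,t_2]$, minus the number of pieces of $\cM$ with $t\in[t_1-\ell,t_2+\ell]$. Let $\mathcal R$ be the event that the wells of $\cM$ are regular. Then
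\[
\EE\Big[\1_{\mathcal R}\,\frac{\prod_{\pp\in\cP}Z_\pp}{\prod_{\pp\in\cM}Z_\pp}\Big]\le C^{|\cP|+|\cM|}\exp\int_{\cW}\big(E(N)-E(N+\nu(t))\big)\,dt .
\]
\end{lemma}

\begin{proof}
Let $\pp_1,\dots,\pp_k$ be the pieces of $\cM$, in the wells $z_1,\dots,z_k$. By \eqref{eq:stayers} and exchangeability, we may replace $\1_{\mathcal R}$ by $(N/\delta n)^k\prod_{i\le k}\1(i\in\cS_{\pp_i})$.

For each $i\le k$, erase $\omega_i$ on the enlarged interval $[t_1-\ell,t_2+\ell]$ of $\pp_i$. Primes denote weights in the potential generated by what remains. Each erased segment stays in its ball $D_{z_i}$, and does not interact with the other balls. So $e^{-3\theta}Z_\pp'\le Z_\pp\le Z_\pp'$ for every piece.

Now integrate \eqref{eq:FK} over the erased segments, with their ends fixed. We drop their mutual interaction, and bound the heat kernels of their first and last time steps by $1$. The result is at most $\prod_{\cM}Z_\pp'$, which cancels the denominator. Next write each $Z_\pp'$ with $\pp\in\cP$ as a path integral, and insert the mutual interaction of these new paths. This costs a factor at most $e^{3\theta}$ per piece.

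What remains is the Feynman-Kac integral for a system with $N+\nu(t)$ particles at time $t$. It is at most $\langle F\Psi,\mathcal XF\Psi\rangle$, where $F=\prod_{i\le k}\1_{Q_{z_i}}(x_i)$. The operator $\mathcal X$ is a time-ordered product of two kinds of factors. The first are the semigroups generated by $E(N)-H_{N+\nu}$. The second are $2(|\cP|+|\cM|)$ maps that create or integrate out one variable with the function $\1_{B_z}$, each of norm $|B_z|^{1/2}$. Hence $\|\mathcal X\|$ is bounded by the right side of the lemma.

Finally, exchangeability and $N!/(N-k)!\ge(N/3)^k$ give $\|F\Psi\|^2\le(3/N)^k\,\EE\prod_iN_{z_i}$. Proposition~\ref{pro:visits} with $r=0$, combined with H\"older's inequality, gives $\EE\exp(\sum_iN_{z_i}/n)\le C^k$. So $\|F\Psi\|^2\le(Cn/N)^k$, which compensates the first factor.
\end{proof}

\begin{lemma}[\textbf{Regular wells}]\label{lem:regular}\mbox{}\\
For $R$ large enough, the events that wells are not regular form a rare family.
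\end{lemma}

\begin{proof}
Apply Proposition~\ref{pro:visits} with $b=1$, a small fixed $\alpha$, and $r=0$, $R$ and $L/2-r_0$. By \eqref{eq:sfa} and \eqref{eq:params}, the failure of (R1) or (R2) is rare, with $p\le C|\cW|e^{-cn}$. Note that $|\cW|\le n$.

Suppose that (R2) holds and (R3) fails. Then $Q_z$ never contains more than $8\delta n$ particles, so $W_t\le c_1/4$ on $D_z$. For large $R$ there is a smooth normalized $\phi\ge0$, supported in $B_z$, with $\langle\phi,h\phi\rangle\le e_0+c_1/4$. Since $\1_{B_z}\ge c\phi$, Jensen's inequality gives $Z_z\ge c\,e^{-2\tau(e_0+c_1/2)}$. On the other hand, Lemma~\ref{lem:widom} with $\cM=\emptyset$ and \eqref{eq:costlow} give
\[
\EE\prod_{z\in S}Z_z\le\big(Ce^{-2\tau(e_0+c_1)}\big)^{|S|}.
\]
By Markov's inequality these events are rare, with $p=Ce^{-c_1\tau}$.
\end{proof}

\subsection{Tunneling particles}

Let $\{z,z'\}$ be a bond. A path of duration $\ell$ is a \emph{resting link} at $z$ if it stays in $D_z$ and has both ends in $B_z$. It is a \emph{tunneling link} from $z$ to $z'$ if it goes from $B_z$ to $B_{z'}$ and stays within distance $R+1$ of the segment $[z,z']$. Such paths only interact with particles in $Q_z\cup Q_{z'}$. If both wells are regular, they feel a potential $W_t\le C$. In that case Appendix~\ref{app:links} shows that, with both ends prescribed,
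\begin{equation}\label{eq:links}
\text{resting links have weight in }[L^{-C},1],\quad\text{tunneling links in }[L^{-C}T,CT].
\end{equation}

The allowed crossing times form the set $\cT=\cT_-\cup\cT_+$, where
\[
\cT_-=\{-(J+2)\ell,\dots,-3\ell\},\qquad\cT_+=\{2\ell,\dots,(J+1)\ell\}.
\]
For $t\in\cT$, removing $(-\ell,\ell)$ and $(t,t+\ell)$ from $[-\tau,\tau]$ leaves three intervals. Assign those before $t$ to the well $z$ and the others to $z'$. Let $P_{zz'}(t)$ be the product of the weights $Z_\pp$ of these three pieces.

A path on $\cW$ is a \emph{hopper} from $z$ to $z'$ if, for some $t\in\cT$:
\begin{itemize}
\item on each of the three pieces it is one of the paths counted by $Z_\pp$;
\item on $[t,t+\ell]$ it is a tunneling link from $z$ to $z'$;
\item on each of the four remaining intervals of length $\ell$ it is a resting link.
\end{itemize}
The time $t$ is then unique. At time $0$ the hopper is in $B_{z'}$ if $t\in\cT_-$, and in $B_z$ if $t\in\cT_+$.

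We call the bond \emph{balanced} if both wells are regular and, for both orientations, the averages over $t\in\cT$ of $P_{zz'}(t)/Z_z$ and of $Z_z/P_{zz'}(t)$ are at most $q$.

\begin{lemma}[\textbf{Balanced bonds}]\label{lem:balanced}\mbox{}\\
For $\kappa$ large enough, the events that bonds are not balanced form a rare family. On a balanced bond, let $G$ be the weight of the hoppers from $z$ to $z'$ with prescribed ends and a prescribed position in $B_z\cup B_{z'}$ at time $0$. Then
\begin{equation}\label{eq:G}
\tfrac12q^{-2}\,TJZ_z\le G\le2q^2\,TJZ_z .
\end{equation}
\end{lemma}

\begin{proof}
Take a separated set $S$ of bonds, with an orientation and a time $t\in\cT$ for each. Apply Lemma~\ref{lem:widom} to the product over $S$ of $P_{zz'}(t)/Z_z$, or of its inverse. In both cases as many trajectories are added as removed, except near the ends of the pieces. More precisely, the negative part of $\nu$ satisfies $\int\nu_-\le6\ell|S|$. Lemma~\ref{lem:cost} gives $E(N)-E(N+\nu)\le\bar\mu\nu_-$, so the expectation is at most $L^{C|S|}$. Averaging over the times and using Markov's inequality, we obtain $p=L^C/q$ for the failure of one of the averaged bounds between regular wells. With Lemma~\ref{lem:regular}, this proves the first claim.

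On a balanced bond, Cauchy-Schwarz gives
\[
\frac{JZ_z}{2q}\le\sum_{t\in\cT_\pm}P_{zz'}(t)\le2qJZ_z .
\]
By \eqref{eq:links}, the five links together contribute a factor between $T/q$ and $qT$. This proves \eqref{eq:G}.
\end{proof}

The hoppers \emph{of a bond} are the particles whose trajectory is a hopper in one of its two directions. Put $k_1=\lceil q^5\rceil$.

\begin{lemma}[\textbf{Number of hoppers}]\label{lem:many}\mbox{}\\
The events that a bond is balanced and has fewer than $k_1$ hoppers form a rare family.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the intersection of these events over a separated set $S$ of bonds $\beta=\{z,z'\}$. Fix distinct labels $i_\beta,j_\beta$. By \eqref{eq:stayers} and exchangeability,
\[
\PP(\mathcal A)\le\Big(\frac N{\delta n}\Big)^{2|S|}\PP\big(\mathcal A,\ i_\beta\in\cS_z,\ j_\beta\in\cS_{z'}\text{ for all }\beta\in S\big).
\]
In \eqref{eq:FK}, fix the ends of these $2|S|$ trajectories and all the other trajectories. Primes denote weights in the potential generated by the latter. The integral over the $2|S|$ trajectories is at most $\prod_\beta Z_z'Z_{z'}'$.

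If this integral is not zero, then \eqref{eq:G} holds for some choice of these trajectories. The hoppers from $z$ to $z'$ with prescribed ends then have primed weight at least $cq^{-2}TJZ_z'$, and similarly in the other direction.

Now exchange the final positions of $i_\beta$ and $j_\beta$, which does not change $\Psi$, and let both particles be hoppers. Their mutual interaction costs at most a factor $e^{-\theta}$. So the last probability is at most $(Cq^2/TJ)^{2|S|}$ times the probability that every $\beta\in S$ has at most $k_1+1$ hoppers, including $i_\beta$ and $j_\beta$. By exchangeability, that probability is at most $(3(k_1+1)/N)^{2|S|}$. Altogether, by \eqref{eq:params},
\[
\PP(\mathcal A)\le\Big(\frac{Cq^2k_1}{nTJ}\Big)^{2|S|}\le\Big(\frac Cq\Big)^{2|S|}.\qedhere
\]
\end{proof}

\subsection{Conditional independence}

Fix two distinct wells $z_1,z_2$. For $a=1,2$, let $\mathcal R_a$ be the set of particles that stay in $D_{z_a}$ during $\cW$ and lie in $B_{z_a}$ at the times $-1,0,1$. If it is not empty, choose a uniformly random member, called a \emph{tag}. Let $\xi_a$ be its position at time $0$.

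\begin{lemma}[\textbf{Free hoppers}]\label{lem:free}\mbox{}\\
On an enlarged probability space there are a $\sigma$-field $\cF$, an $\cF$-measurable set of hoppers called \emph{free}, and an event $\mathcal G_0\in\cF$ of probability $1-o(1)$, with the following properties.
\begin{itemize}
\item[$(a)$] On $\mathcal G_0$ both tags exist. Given $\cF$, the positions at time $0$ of the tags and of the free hoppers are independent, and all other positions are known. A free hopper of $\{z,z'\}$ is uniformly distributed on $B_z\cup B_{z'}$. The point $\xi_a$ has a density bounded by $C\1_{B_{z_a}}$.
\item[$(b)$] The events that a bond has fewer than $q^{1/2}$ free hoppers form a rare family.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{Selection.} On each bond with at least $k_1$ hoppers, select the $k_1$ with the smallest labels. Select also the tags. Each particle has a class: hopper of a given oriented bond, member of $\mathcal R_1$ or $\mathcal R_2$, or none of these. Condition on all classes, on the labels of the tags, and on the following \emph{frozen} data:
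\begin{itemize}
\item the trajectories on $\cW$ of the unselected particles;
\item the ends of the selected hoppers;
\item the trajectories of the tags outside $(-1,1)$.
\end{itemize}
The selection depends only on the classes. So by \eqref{eq:FK}, the remaining segments have a law proportional to
\[
\prod_i\pi_i(d\zeta_i)\prod_{i<j}e^{-U_{ij}(\zeta_i,\zeta_j)},\qquad0\le U_{ij}\le\theta .
\]
Here $\pi_i$ is the normalized weight on the class of $i$, in the potential generated by the frozen trajectories. Call two selected particles neighbors if their bonds or wells share a well. Each has at most $13k_1$ neighbors, and $U_{ij}=0$ for other pairs.

\smallskip
\noindent\textbf{Decoupling.} As in \cite{EdwSok}, declare each pair of neighbors \emph{open} with probability $1-e^{U_{ij}-\theta}\le\theta$, independently given the trajectories. A pair that is not open contributes the constant factor $e^{-\theta}$ to the joint law. Call a selected particle \emph{isolated} if it belongs to no open pair. Condition further on the set of open pairs and on the segments of the non-isolated particles. The isolated particles are then independent, with laws $\pi_i$.

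The events that a bond has a non-isolated selected hopper are rare, with $p\le13k_1^2\theta=o(1)$ by \eqref{eq:params}. Likewise, the tags are isolated with probability $1-o(1)$.

\smallskip
\noindent\textbf{Splitting.} On the region explored by the hoppers of a bond, the frozen potential differs from $W_t$ by at most $13k_1gw(0)$. This changes weights by a bounded factor, since $k_1\theta\le1$. If the bond is balanced, \eqref{eq:G} therefore shows that under $\pi_i$ the position at time $0$ of each selected hopper has a density $p_i$ with
\begin{equation}\label{eq:minor}
p_i\ge\eta\,\mathsf u,\qquad\eta=cq^{-4},
\end{equation}
where $\mathsf u$ is the uniform density on $B_z\cup B_{z'}$. Whether \eqref{eq:minor} holds is determined by the conditioning.

We use the splitting of \cite{Nummelin}. Declare each isolated hopper satisfying \eqref{eq:minor} \emph{free} with probability $\eta\mathsf u/p_i$, evaluated at its position at time $0$. Conditionally, these hoppers are free independently with probability $\eta$, and the free ones have law $\mathsf u$. Let $\cF$ be generated by all the previous conditioning, the list of free hoppers, and the positions at time $0$ of the other selected hoppers.

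Since $\eta k_1\ge cq$, a bond with $k_1$ isolated hoppers satisfying \eqref{eq:minor} has fewer than $q^{1/2}$ free ones with conditional probability at most $e^{-cq}$, independently of the other bonds. Together with Lemmas~\ref{lem:balanced} and~\ref{lem:many}, this proves $(b)$.

If $z_a$ is regular, its tag exists and the frozen potential is bounded on $D_{z_a}$. The heat kernels in $D_{z_a}$ over unit times, between points of $B_{z_a}$, are then bounded above and below by constants. So the density of $\xi_a$ under its law $\pi_i$ is at most $C$. Let $\mathcal G_0$ be the event that both tags exist, are isolated and satisfy this bound. Then $(a)$ holds.
\end{proof}

\subsection{Moving a particle, following Benjamini-Pemantle-Peres}\label{sec:transport}

Let $X$ be the unordered configuration at time $0$.

\begin{proposition}[\textbf{The missing particle cannot be located}]\label{pro:TV}\mbox{}\\
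If $z_1$ and $z_2$ differ in one coordinate only, the laws of $X\setminus\{\xi_1\}$ and $X\setminus\{\xi_2\}$ are at total variation distance $o(1)$, uniformly in $z_1,z_2$.
\end{proposition}

\begin{proof}
Call a well \emph{blocked} if one of its bonds has fewer than $q^{1/2}$ free hoppers. The set of blocked wells is $\cF$-measurable, and the corresponding events are rare. Proposition~\ref{pro:routes} provides an event $\mathcal G\in\cF$ of probability $1-o(1)$. On $\mathcal G$ it provides an $\cF$-measurable law on self-avoiding routes $\Gamma$ of unblocked wells from $z_1$ to $z_2$, such that
\begin{equation}\label{eq:chi}
\EE[\1_{\mathcal G}\Xi]=o(1),\qquad\Xi:=\EE_{\Gamma,\Gamma'}\exp\big(q^{-1/2}|\Gamma\cap\Gamma'|\big)-1 .
\end{equation}
Here $\Gamma,\Gamma'$ are independent routes. We condition on $\cF$ and work on $\mathcal G\cap\mathcal G_0$. Let $m=(m_z)$ be the numbers of free hoppers in the wells at time $0$.

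The configuration $X\setminus\{\xi_1\}$ consists of known points, the free hoppers, and $\xi_2$. We first replace $\xi_2$ by a uniform point of $B_{z_2}$. Given $m$, the unordered set formed by $\xi_2$ and the free hoppers in $B_{z_2}$ has a density with respect to $m_{z_2}+1$ independent uniform points. This density is an average of $m_{z_2}+1$ independent bounded variables of mean one. So the replacement costs at most $C(m_{z_2}+1)^{-1/2}$ in total variation, which is $O(q^{-1/4})$ on average. We do the same for $\xi_1$ in $X\setminus\{\xi_2\}$. It then remains to compare the laws of $m+\delta_{z_2}$ and $m+\delta_{z_1}$.

Each free hopper chooses an end of its bond by a fair coin. Let $\mathsf P$ be the law of all these coins. Given $\Gamma$, pick one free hopper uniformly on each bond of $\Gamma$. Let $\mathsf P_\Gamma^+$ be the law obtained by forcing these hoppers to the ends that come later along $\Gamma$. Let $\mathsf P_\Gamma^-$ force them to the earlier ends. Passing from the second choice to the first moves one particle from $z_1$ to $z_2$. Hence $m+\delta_{z_1}$ under $\mathsf P_\Gamma^+$ has the same law as $m+\delta_{z_2}$ under $\mathsf P_\Gamma^-$.

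The density of $\mathsf P_\Gamma^\pm$ with respect to $\mathsf P$ is $\prod_{\beta\subset\Gamma}(1\pm\bar\sigma_\beta)$. Here $\bar\sigma_\beta$ is the average of the coins of the bond $\beta$, counted $+1$ in the direction of $\Gamma$ and $-1$ otherwise. These averages are independent and centered, with variance at most $q^{-1/2}$. So the scalar product in $L^2(\mathsf P)$ of the densities for $\Gamma$ and $\Gamma'$ is at most $\exp(q^{-1/2}|\Gamma\cap\Gamma'|)$.

It follows that the density of $\EE_\Gamma\mathsf P_\Gamma^\pm$ has variance at most $\Xi$. The laws of $m+\delta_{z_1}$ and $m+\delta_{z_2}$ under $\mathsf P$ are thus at distance at most $\sqrt\Xi$. We conclude by \eqref{eq:chi}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}$(i)$}

The last ingredient is the usual mean-field estimate inside a well.

\begin{lemma}[\textbf{Condensation in each well}]\label{lem:MF}\mbox{}\\
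We have $\langle u_z,\gamma u_z\rangle=n(1-o(1))$ and $\EE|N_z-n|=o(n)$.
\end{lemma}

\begin{proof}
Let $e_{\rm H}$ be the Hartree energy of $\uH$, and $\mathcal D(\sigma)=\iint w(x-y)\,d\sigma(x)d\sigma(y)\ge0$. The lowest eigenvalue of $-\Delta+|x|^s+\lambda w*\uH^2$ is $\mu_0=e_{\rm H}+\frac\lambda2\mathcal D(\uH^2)$.

A product trial state built from cut-off translates of $\uH$ gives $E(N)\le N(e_{\rm H}+o(1))$. Drop the interaction between cells and use periodicity. The energy of $\Psi$ in the cell $Q$ is then at most $n(e_{\rm H}+o(1))$, and $\EE N_0=n$. Put $\sigma=\sum_{x_i\in Q}\delta_{x_i}-n\uH^2$. Expanding $\mathcal D(\sigma)$, we obtain
\[
\Big\langle\sum_{x_i\in Q}\big(h^Q+\lambda w*\uH^2-\mu_0\big)_i\Big\rangle_\Psi+\frac g2\,\EE\mathcal D(\sigma)\le o(n)+\frac{\lambda w(0)}2=o(n).
\]
Lemma~\ref{lem:onebody} gives the first claim, and also $\EE\mathcal D(\sigma)=o(n^2)$.

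For fixed $r>r_0$ let $f=w*\1_{B(0,r)}/\int w$. Then $0\le f\le1$, and $f=1$ on $B(0,r-r_0)$. By Cauchy-Schwarz, $|\int f\,d\sigma|\le C_r\mathcal D(\sigma)^{1/2}$. The bound on the potential energy gives $\EE|\int(1-f)\,d\sigma|\le Cn(r-r_0)^{-s}$. Since $N_0-n=\int d\sigma$ and $r$ is arbitrary, the second claim follows.
\end{proof}

For $Y\in\Lambda^{N-1}$ define
\[
\rho_z(Y)=\frac Nn\int_{Q_z}\Psi(x,Y)^2dx,\qquad\Psi_z(Y)=\sqrt{\frac Nn}\int u_z(x)\Psi(x,Y)\,dx .
\]
The function $\rho_z$ is a symmetric probability density. For a symmetric function $F$,
\[
\int F\rho_{z_a}=\EE\,\frac1n\sum_{x_i\in Q_{z_a}}F(X\setminus\{x_i\}),\qquad\EE F(X\setminus\{\xi_a\})=\EE\,\frac1{|\mathcal R_a|}\sum_{i\in\mathcal R_a}F(X\setminus\{x_i\}),
\]
with an arbitrary convention when $\mathcal R_a$ is empty. If $|F|\le1$, these differ by at most
\[
\frac2n\,\EE\big(N_{z_a}-|\mathcal R_a|\big)+\frac1n\,\EE|N_{z_a}-n|\le C_2e^{-2\sfa(R-1)}+o(1).
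\]
Here we used Lemma~\ref{lem:MF}, the bound $N_z-|\mathcal R_a|\le\cV_z^R([-1,1])+\cV_z^{L/2-r_0}(\cW)$ for $z=z_a$, and Proposition~\ref{pro:visits} with Jensen's inequality. The constant $C_2$ does not depend on $R$.

Any two wells are joined by at most three moves along coordinate axes. Proposition~\ref{pro:TV} thus gives, for all $z,z'$,
\[
\|\sqrt{\rho_z}-\sqrt{\rho_{z'}}\|_2^2\le\|\rho_z-\rho_{z'}\|_1\le6C_2e^{-2\sfa(R-1)}+o(1).
\]
By Cauchy-Schwarz, $0\le\Psi_z\le\sqrt{\rho_z}$. Hence, by Lemma~\ref{lem:MF},
\[
\|\sqrt{\rho_z}-\Psi_z\|_2^2\le\int(\rho_z-\Psi_z^2)=1-\frac{\langle u_z,\gamma u_z\rangle}n=o(1).
\]
Therefore
\[
\frac{\langle u_z,\gamma u_{z'}\rangle}n=\langle\Psi_z,\Psi_{z'}\rangle\ge1-3C_2e^{-2\sfa(R-1)}-o(1).
\]
Choosing $R$ large in terms of $\eps$, then $\kappa$ and $L_0$, we obtain \eqref{eq:LRO}. \qed

\appendix

\section{Weights of links}\label{app:links}

We prove \eqref{eq:links}. Since $0\le W_t\le C$, the potential $W_t$ only contributes a factor between $e^{-C\ell}=L^{-2C}$ and $1$, so we omit it. For resting links, the upper bound is given by the free heat kernel. The lower bound follows by keeping the paths that stay in $B(z,R+1)$.

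\medskip
\noindent\textbf{Upper bound for tunneling links.} Let $\varrho$ be the distance from $z$ in the metric $V\,dx^2$. Then $\varrho(z')\ge2A(L/2)$. Since $|\nabla\varrho|^2\le V$, we have $\|e^{\varrho}e^{-th}e^{-\varrho}\|\le1$ for all $t\ge0$ (see \cite{Davies}). So the integral of the kernel $e^{-th}(x,y)$ over $B(z,R+1)\times B(z',R+1)$ is at most $CT$. This kernel is a non-negative subsolution of $2\partial_t-\Delta_x-\Delta_y$. The parabolic mean value inequality gives $e^{-\ell h}(x,y)\le CT$ on $B_z\times B_{z'}$.

\medskip
\noindent\textbf{Lower bound for tunneling links.} Fix $x\in B_z$ and $y\in B_{z'}$. Let $\zeta$ go straight from $x$ to $z$ in unit time, and then along $[z,z']$ with speed $2\sqrt{1+V}$. The second stage takes a time at most $1+\log L$. Then $\zeta$ rests at $z'$, and goes straight to $y$ in the last unit of time. Its action satisfies
\[
\int_0^\ell\Big(\frac{|\dot\zeta|^2}4+V(\zeta)\Big)dt\le2\int_0^{L/2}\sqrt{1+r^s}\,dr+C\le2A(L/2)+C\log L .
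\]

Put $r(t)=1+\operatorname{dist}(\zeta(t),\LL)$. We keep only the paths $\zeta+\xi$, where $\xi$ is a bridge from $0$ to $0$ with $|\xi(t)|^2\le r(t)^{1-s/2}$. These are tunneling links. The interval $[0,\ell]$ splits into $O(\log L)$ intervals on which $r$ varies by a bounded factor, each of length comparable to $r^{1-s/2}$. By Brownian scaling and the Markov property, each interval costs a constant factor. So the set of such $\xi$ has Wiener measure at least $L^{-C}$.

This set is symmetric under $\xi\mapsto-\xi$. Apply the Cameron-Martin formula and average the integrands at $\xi$ and $-\xi$. By convexity of the exponential, the term linear in $\xi$ can be dropped. Moreover $V\le|\cdot-z''|^s$ for the well $z''$ nearest to $\zeta(t)$, so
\[
\tfrac12\big(V(\zeta+\xi)+V(\zeta-\xi)\big)\le V(\zeta)+Cr^{s-2}|\xi|^2\le V(\zeta)+Cr^{s/2-1}.
\]
The last term integrates to $O(1)$ on each of the $O(\log L)$ intervals. The weight is therefore at least $L^{-C}e^{-2A(L/2)}=L^{-C}T$.

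\section{Random routes}\label{app:routes}

Here we rescale the wells to the points of $(\Z/M\Z)^3$, with $M\ge10$. The multi-scale paths below are a variant of those in \cite{BPP,HagMos}. Detours around obstacles are used in the same way in \cite{OAI1,OAI3}.

\begin{proposition}[\textbf{Routes among obstacles}]\label{pro:routes}\mbox{}\\
Let $p,\alpha>0$ be small enough. Let $\mathcal B$ be a random set of sites with $\PP(S\subset\mathcal B)\le p^{|S|}$ for all $S$. Let $z_1\ne z_2$ differ in one coordinate only. There is an event $\mathcal G$, determined by $\mathcal B$, with $\PP(\mathcal G^c)\le Cp$. On $\mathcal G$ there is a law, determined by $\mathcal B$, on self-avoiding nearest-neighbor paths from $z_1$ to $z_2$ that avoid $\mathcal B$. Two conditionally independent samples $\Gamma,\Gamma'$ satisfy
\[
\EE\Big[\1_{\mathcal G}\big(e^{\alpha|\Gamma\cap\Gamma'|}-1\big)\Big]\le C(p+\alpha).
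\]
\end{proposition}

\begin{proof}
\textbf{Step 1. Paths without obstacles.} We may take $z_1=0$ and $z_2=(m,0,0)$ with $1\le m\le M/2$. For $j\ge0$ and $k\in\Z$ let $h_{jk}(t)=(2^j-|t-k2^j|)_+$. Define
\[
\xi(t)=c\sum_{j,k}2^{-j/4}U_{jk}h_{jk}(t)\in\R^2 .
\]
The sum is over the functions $h_{jk}$ supported in $[0,m]$, and the $U_{jk}$ are independent and uniform in $[-1,1]^2$. For small $c$, the function $\xi$ is $\frac12$-Lipschitz. It vanishes at $0$ and $m$, so $|\xi|\le M/8$.

Let $\Gamma_0$ join the lattice points nearest to $(t,\xi(t))$, $t=0,\dots,m$, by shortest paths. For an independent copy $\Gamma_0'$, the Lipschitz bound gives
\[
\Sigma:=\sum_{a\in\Gamma_0,\,a'\in\Gamma_0'}e^{-|a-a'|}\le C\sum_{t=0}^mF_t,\qquad F_t:=e^{-|\xi(t)-\xi'(t)|/2}.
\]

Take integers $0=t_0\le t_1<\dots<t_k\le m$, and put $r_i=\min(t_i-t_{i-1},m-t_i)$. If $r_i\ge2$, some $h_{jk'}$ with $2^{j+1}\le r_i<2^{j+2}$ is supported in $(t_{i-1},m)$ and is at least $2^{j-1}$ at $t_i$. Its coefficient does not affect $\xi(t_1),\dots,\xi(t_{i-1})$, and gives $\xi(t_i)$ a conditional density at most $Cr_i^{-3/2}$. If $r_i<2$ we use $F_{t_i}\le1$. Integrating over these coefficients, starting from the last, we get
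\[
\EE\prod_{i\le k}F_{t_i}\le\prod_{i\le k}C(1+r_i)^{-3/2}.
\]
Given $t_{i-1}$, the sum of $(1+r_i)^{-3/2}$ over $t_i$ is bounded uniformly in $m$. Expanding the product, we obtain for small $\alpha'>0$
\begin{equation}\label{eq:Sigma}
\EE\,e^{\alpha'\Sigma}\le\EE\prod_t(1+C\alpha'F_t)\le\sum_{k\ge0}(C\alpha')^k\le1+C\alpha'.
\end{equation}

\smallskip
\noindent\textbf{Step 2. Detours.} Lift $\mathcal B$ periodically to $\Z^3$. A \emph{cluster} is a component of this set when sites at sup-distance one are joined. The \emph{exterior} of a finite cluster is the set of sites joined to infinity by a nearest-neighbor path avoiding it.

Let $\mathcal G$ be the event that all clusters have fewer than $M$ sites and contain $z_1,z_2$ in their exterior. There are at most $C^k$ connected sets of size $k$ through a given site. A cluster of size $k$ that contains or surrounds $z_a$ meets a fixed ray from $z_a$ within distance $k$. Hence
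\[
\PP(\mathcal G^c)\le M^3(Cp)^M+2\sum_{k\ge1}k(Cp)^k\le Cp .
\]

By a theorem of Kesten, in the form given in \cite{Timar}, the exterior sites at sup-distance one from a finite cluster form a nearest-neighbor connected set. These sites are not in $\mathcal B$. On $\mathcal G$, follow $\Gamma_0$ until it is about to enter a cluster. The current site belongs to this boundary set, and so does the site following the last visit of $\Gamma_0$ to the cluster. Join the two within the boundary set, and continue. Project the resulting path to the torus and erase its loops. This defines $\Gamma$.

\smallskip
\noindent\textbf{Step 3. Intersections.} Consider the components $\mathcal C$ of $\mathcal B$ in the torus when sites at sup-distance at most two are joined. Call a set \emph{shared} if its sup-neighborhood of radius one meets both $\Gamma_0$ and $\Gamma_0'$. By construction, on $\mathcal G$,
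\[
|\Gamma\cap\Gamma'|\le\Sigma+27\sum_{\mathcal C\text{ shared}}|\mathcal C| .
\]
Fix $\Gamma_0,\Gamma_0'$, and assume $e^{27\alpha}\le2$. Summing over the possible families of disjoint shared components,
\[
\EE\exp\Big(27\alpha\sum_{\mathcal C\text{ shared}}|\mathcal C|\Big)\le\exp\Big(\sum_{\mathcal C'}(2p)^{|\mathcal C'|}\Big)\le e^{Cp\Sigma},
\]
where $\mathcal C'$ runs over all shared sets that are connected in the above sense. In the last step we used that such a set, if close to $a\in\Gamma_0$ and $a'\in\Gamma_0'$, has at least $c|a-a'|$ sites. The result now follows from \eqref{eq:Sigma} with $\alpha'=\alpha+Cp$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMMSS} E.~Abbe, L.~Massouli\'e, A.~Montanari, A.~Sly, N.~Srivastava, \emph{Group synchronization on grids}, Math. Stat. Learn. 1 (2018), 227--256.

\bibitem{ALSSY} M.~Aizenman, E.~H. Lieb, R.~Seiringer, J.~P. Solovej, J.~Yngvason, \emph{Bose-Einstein quantum phase transition in an optical lattice model}, Phys. Rev. A 70 (2004), 023612.

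\bibitem{BPP} I.~Benjamini, R.~Pemantle, Y.~Peres, \emph{Unpredictable paths and percolation}, Ann. Probab. 26 (1998), 1198--1211.

\bibitem{BLMP} L.~Bo{\ss}mann, N.~Leopold, D.~Mitrouskas, S.~Petrat, \emph{A note on the binding energy for bosons in the mean-field limit}, J. Stat. Phys. 191 (2024).

\bibitem{Davies} E.~B. Davies, \emph{Heat kernels and spectral theory}, Cambridge University Press, 1989.

\bibitem{EdwSok} R.~G. Edwards, A.~D. Sokal, \emph{Generalization of the Fortuin-Kasteleyn-Swendsen-Wang representation and Monte Carlo algorithm}, Phys. Rev. D 38 (1988), 2009--2012.

\bibitem{FFU} R.~Fern\'andez, J.~Fr\"ohlich, D.~Ueltschi, \emph{Mott transition in lattice boson models}, Comm. Math. Phys. 266 (2006), 777--795.

\bibitem{Fisher} M.~P.~A. Fisher, P.~B. Weichman, G.~Grinstein, D.~S. Fisher, \emph{Boson localization and the superfluid-insulator transition}, Phys. Rev. B 40 (1989), 546--570.

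\bibitem{GarSpe} C.~Garban, T.~Spencer, \emph{Continuous symmetry breaking along the Nishimori line}, J. Math. Phys. 63 (2022), 093302.

\bibitem{GreSei} P.~Grech, R.~Seiringer, \emph{The excitation spectrum for weakly interacting bosons in a trap}, Comm. Math. Phys. 322 (2013), 559--591.

\bibitem{Greiner} M.~Greiner, O.~Mandel, T.~Esslinger, T.~W. H\"ansch, I.~Bloch, \emph{Quantum phase transition from a superfluid to a Mott insulator in a gas of ultracold atoms}, Nature 415 (2002), 39--44.

\bibitem{HagMos} O.~H\"aggstr\"om, E.~Mossel, \emph{Nearest-neighbor walks with low predictability profile and percolation in $2+\epsilon$ dimensions}, Ann. Probab. 26 (1998), 1212--1231.

\bibitem{Lewin} M.~Lewin, \emph{Geometric methods for nonlinear many-body quantum systems}, J. Funct. Anal. 260 (2011), 3535--3595.

\bibitem{LNSS} M.~Lewin, P.~T. Nam, S.~Serfaty, J.~P. Solovej, \emph{Bogoliubov spectrum of interacting Bose gases}, Comm. Pure Appl. Math. 68 (2015), 413--471.

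\bibitem{LyoZhe} T.~J. Lyons, W.~Zheng, \emph{A crossing estimate for the canonical process on a Dirichlet space and a tightness result}, Ast\'erisque 157--158 (1988), 249--271.

\bibitem{NamRad} P.~T. Nam, S.~Rademacher, \emph{Exponential bounds of the condensation for dilute Bose gases}, arXiv:2307.10622.

\bibitem{Nummelin} E.~Nummelin, \emph{A splitting technique for Harris recurrent Markov chains}, Z. Wahrsch. Verw. Gebiete 43 (1978), 309--318.

\bibitem{OlgRou} A.~Olgiati, N.~Rougerie, \emph{The Hartree functional in a double well}, arXiv:2004.14729.

\bibitem{OlgRouSpe} A.~Olgiati, N.~Rougerie, D.~Spehner, \emph{Bosons in a double well: two-mode approximation and fluctuations}, arXiv:2101.08690.

\bibitem{OAI1} OpenAI, \emph{Ground-state condensation in the dilute hard-sphere gas}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{OAI2} OpenAI, \emph{A density-uniform condensate bound for dilute Bose gases}, preprint, September 2026, \texttt{github.com/openai/math}.

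\bibitem{OAI3} OpenAI, \emph{Bose-Einstein condensation at positive temperature in the dilute hard-sphere gas}, preprint, October 2026, \texttt{github.com/openai/math}.

\bibitem{PerSly} Y.~Peres, A.~Sly, \emph{Rigidity and tolerance for perturbed lattices}, arXiv:1409.4490.

\bibitem{RouSpe} N.~Rougerie, D.~Spehner, \emph{Interacting bosons in a double-well potential: localization regime}, arXiv:1612.05758.

\bibitem{Timar} \'A.~Tim\'ar, \emph{Boundary-connectivity via graph theory}, Proc. Amer. Math. Soc. 141 (2013), 475--480.

\bibitem{Widom} B.~Widom, \emph{Some topics in the theory of fluids}, J. Chem. Phys. 39 (1963), 2808--2812.

\bibitem{Yarotsky} D.~A. Yarotsky, \emph{Ground states in relatively bounded quantum perturbations of classical lattice systems}, Comm. Math. Phys. 261 (2006), 799--819.

\end{thebibliography}

\end{document}
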